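\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bg}{\overline{g}}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\bV}{d\overline{V}}
\newcommand{\hR}{\widehat{dR}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

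\begin{document}

\title[Scalar curvature bounded below is a measure]
{Scalar curvature measure and Dirac operator for limits of metrics with
scalar curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a continuous Riemannian metric is a uniform limit of smooth metrics
with a common lower scalar curvature bound then, after a homeomorphism, its scalar
curvature exists as a measure with values in half densities. In the spin case its
Dirac operator is essentially self-adjoint, satisfies the Lichnerowicz formula and has
the topological index. The same holds for limits under a lower scalar curvature
bound and an almost Euclidean entropy bound.
\end{abstract}


\maketitle

\section{Introduction} \label{sect1}

A lower bound on scalar curvature has a meaning for metrics that are only continuous.
A continuous metric on a closed manifold has \emph{scalar curvature at least $\kappa$
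in the $C^0$ sense} if it is a uniform limit of smooth metrics with $R \ge \kappa$.
Gromov \cite{Gromov} proved that a smooth metric with this property has $R \ge \kappa$.
Bamler \cite{Bamler} gave a proof by Ricci flow, and Burkhardt-Guim \cite{BG}
characterized the property by means of a Ricci flow coming out of the continuous metric.
These results say when the scalar curvature is bounded below. They do not say what the
scalar curvature is.

Lott \cite{Lott25} compares this with convexity. A limit of smooth convex functions
has a second derivative, which is a measure, and one would like the same to be true of
scalar curvature. For noncollapsed limits with a lower sectional curvature bound this
was proved by Lebedeva and Petrunin \cite{LP}; see \cite{Lott22} for an approach by
Ricci flow. Without such curvature bounds, the known definitions of distributional scalar
curvature start from a hypothesis on the first derivatives of the metric.
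Geroch--Traschen \cite{GT} and Lee--LeFloch \cite{LL} assume that the metric is
$W^{1,2}$-regular and biLipschitz to a smooth metric. The following weaker hypothesis,
in which $|g| = \det(g_{\mu \nu})$, is Assumption 2 of \cite{Lott25}.

\begin{assumption} \label{ass1}
The components $e_a^{\: \mu}$ of a local orthonormal frame, its connection coefficients
$\omega_{abc}$ and the functions $e_a^{\: \mu} \partial_\mu \log |g|$ are square
integrable in coordinate charts against $|g|^{1/4} dx^1 \ldots dx^n$.
\end{assumption}

Under Assumption \ref{ass1}, Lott shows that $R \sqrt{\dvol_g}$ makes sense as a
distributional half density $\hR$, and that the Dirac operator $\hD$ on spinors twisted by
quarter densities is a densely defined symmetric operator. He leaves open when $\hD$ is
essentially self-adjoint.

In this paper we show that Assumption \ref{ass1} is a consequence of the lower scalar
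curvature bound, once the coordinates are chosen correctly. All manifolds are closed and
connected, of dimension $n \ge 2$.

\begin{theorem} \label{thm1}
Let $g$ be a continuous metric on $M$ whose scalar curvature is bounded below in the
$C^0$ sense. There is a homeomorphism $\Phi : M \rightarrow M$, with $\Phi$ and
$\Phi^{-1}$ in $W^{1,p}$ for all $p < \infty$, so that $g_0 = \Phi^* g$ has the following
properties.
\begin{enumerate}
\item $g_0$ is $W^{1,q}$-regular for all $q < 2$ and satisfies Assumption \ref{ass1}.
\item Its scalar curvature $\hR$ is a Radon measure.
\item For each $\kappa \in \R$, we have $\hR \ge \kappa \sqrt{\dvol_{g_0}}$ if and only if
$g$ has scalar curvature at least $\kappa$ in the $C^0$ sense.
\item $\hR$ depends only locally on $g$, in the sense of Proposition \ref{prop5}. On an
open set where $g$ is smooth, or $W^{1,2}$-regular, it is given by the classical, or
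distributional, scalar curvature of $g$.
\end{enumerate}
\end{theorem}

A change of coordinates cannot be avoided, since the pullback of a smooth metric by a
$C^1$-diffeomorphism need not have any weak derivatives.

Theorem \ref{thm1} comes from an {\it a priori} estimate that does not need uniform
convergence. Let $\nu(g, \tau)$ be the infimum of Perelman's entropy $\mu(g, \tau^\prime)$
over $\tau^\prime \in (0, \tau)$. Lee, Naber and Neumayer \cite{LNN} studied metrics with
\begin{equation} \label{1.1}
R \ge - \delta, \qquad \nu(g, 2) \ge - \delta,
\end{equation}
where $\delta$ is small. They obtained $L^p$ bounds on the metric coefficients, a
compactness theorem, and $L^q$ bounds on $R$ for $q < 1$. The limit metrics can be so
degenerate that they do not define a distance function. We show that one also controls
the first derivatives of the metric, and that one reaches the exponent one for $R$ if the
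volume density is replaced by a half density.

\begin{theorem} \label{thm2}
Given $\epsilon > 0$, there is some $\delta = \delta(n, \epsilon) > 0$ with the following
property. If $g$ is a smooth metric on $M$ satisfying (\ref{1.1}), and $\bg$ is the time-one
metric of its Ricci flow, then
\[
\int_M \left( |R_g| + |\nabla^g - \nabla^{\bg}|_g^2 \right) \sqrt{\dvol_g \, \dvol_{\bg}}
\: \le \: \epsilon \vol(M, \bg).
\]
\end{theorem}

The limit spaces then have scalar curvature measures too. The next theorem extends Gromov's
semicontinuity to these measures. It also identifies the scalar curvature that is
gained in the limit, up to dimensional constants.

\begin{theorem} \label{thm3}
Given $q \in (1,2)$, there is some $\delta = \delta(n,q) > 0$ with the following property.
Let $(M_i, g_i)$ be smooth Riemannian $n$-manifolds of uniformly bounded volume that satisfy
(\ref{1.1}). After passing to a subsequence and applying diffeomorphisms, the $g_i$ live on one
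manifold $M$ and converge weakly in $W^{1,q}$ to a metric $g_0$. This metric satisfies
Assumption \ref{ass1} and its scalar curvature $\hR$ is a Radon measure. The half densities
$R_{g_i} \sqrt{\dvol_{g_i}}$ converge weakly to a measure $\rho$, and
\begin{equation} \label{1.2}
c(n) \, \theta \: \le \: \hR - \rho \: \le \: C(n) \, \theta.
\end{equation}
Here $c(n) > 0$, and $\theta \ge 0$ is the defect measure for the $L^2$-convergence of the
Levi-Civita connections, defined in (\ref{7.1}).
\end{theorem}

When scalar-flat metrics converge uniformly to a smooth metric, a sharp bound on the limiting
scalar curvature by the energy of the first derivatives is due to Chen and Ma \cite{CM}. It
corresponds to the right-hand inequality in (\ref{1.2}). The main content of (\ref{1.2}) is the
left-hand inequality.

Our last topic is the Dirac operator. Essential self-adjointness is known for $n \ge 3$ when the
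metric is biLipschitz to a smooth metric and $W^{1,n}$-regular; see \cite{BC} and
\cite[Remark 7]{Lott25}. The metrics above are far less regular.

\begin{theorem} \label{thm4}
Let $g_0$ be as in Theorem \ref{thm1} or Theorem \ref{thm3}, and suppose that $M$ is spin.
Then $\hD$ is essentially self-adjoint on smooth sections, on which it satisfies
\begin{equation} \label{1.3}
\int_M \left( \langle \hD \eta, \hD \psi \rangle - \langle \hn \eta, \hn \psi \rangle \right)
\sqrt{\dvol_{g_0}} = \frac14 \int_M \langle \eta, \psi \rangle \, \hR.
\end{equation}
Its closure has compact resolvent. If $n$ is even then its index is $\widehat{A}(M)$.
In the setting of Theorem \ref{thm3}, the Dirac operators of the $g_i$ converge to it in the
norm resolvent sense.
\end{theorem}

The reason that half densities appear is the following. Along a Ricci flow, write
$\dvol_{g(t)} = e^f \dvol_{g(1)}$ and $dm = \sqrt{\dvol_{g(t)} \dvol_{g(1)}}$. Then
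\[
\frac{d}{dt} \int_M R \, dm = \int_M \left( 2 |\Ric|^2 - \frac12 R (R + \triangle f)
+ \frac14 R |\nabla f|^2 \right) dm.
\]
The time derivative of $R + \triangle f$ is quadratic in $\Ric$ and $\nabla^2 f$. Hence the last
two terms are effectively cubic, and we show that the first term absorbs them. This is an
approximate analog of the monotonicity of Perelman's ${\mathcal F}$-functional \cite{Perelman}, in
which $f$ solves an ordinary differential equation rather than a backward heat equation.

\begin{remark} \label{rem1}
The results concern $\hR$. We do not claim that the untwisted density $R \dvol$ has finite mass,
and $\hR$ does not record the delta function at the vertex of a two dimensional cone of positive
curvature. Nor do we claim that an arbitrary metric satisfying Assumption \ref{ass1}, with $\hR$
bounded below, can be approximated by smooth metrics with scalar curvature bounded below.
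\end{remark}

The paper is organized as follows. Section \ref{sect2} sets up singular metrics and recalls facts
about Ricci flow. Section \ref{sect3} has the basic inequality. In Section \ref{sect4} we construct
the scalar curvature measure and in Section \ref{sect5} we show that it is local.
Theorem \ref{thm1} is proved in Section \ref{sect6}, and Theorems \ref{thm2} and \ref{thm3} in
Section \ref{sect7}. Section \ref{sect8} has a Hardy inequality for spinors, which we use in
Section \ref{sect9} to prove Theorem \ref{thm4}.

\section{Background} \label{sect2}

In this section we describe a class of singular metrics that satisfy Assumption \ref{ass1}, and a
class of Ricci flows. Unless otherwise indicated, $C$ and $c$ are positive constants that depend
only on $n$.

\subsection{Admissible metrics} \label{subsect2.1}

Fix a smooth metric $\bg$, with connection $\bn$ and volume density $\bV$. The spaces $L^p$ and
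$W^{1,p}$ refer to $\bg$. Given a measurable metric $g$ with volume density $dV$, put
\[
dV = e^f \, \bV, \qquad w = e^{-f/4}, \qquad dm = w^2 \, dV = \sqrt{dV \, \bV}.
\]
Let $\Lambda \ge 1$ be the smallest function with $\Lambda^{-2} \bg \le g \le \Lambda^2 \bg$.
Then $|f| \le n \log \Lambda$. As in \cite{BoGa}, we use the isometry
$b = (\bg^{-1} g)^{-1/2}$ from $(TM, \bg)$ to $(TM, g)$. For a tensor field $Y$, put
\[
[Y] = [Y]_g = w^{-1} \, b^* Y, \qquad \text{so that} \qquad
|[Y]|_{\bg}^2 \, \bV = |Y|_g^2 \, dm.
\]
Norms of bracketed tensors are taken with $\bg$. Other norms are taken with $g$, unless there is a
subscript.

If $g \in W^{1,1}$ then $S = \nabla - \bn$ is defined almost everywhere, $|S|$ is comparable to
$|\bn g|$, and $df = \tr S$. Put $p_0 = 100 n^2$.

\begin{definition} \label{def1}
A metric $g \in W^{1,1}$ is \emph{admissible} if $\sup w$, $\| \Lambda \|_{L^{p_0}}$ and
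$\int_M |S|^2 \, dm$ are finite. Admissible metrics $g_i$ \emph{converge weakly} to $g$ if they
converge in measure and these three quantities stay bounded. They \emph{converge strongly} if, in
addition, $[S_i]_{g_i}$ converges in $L^2$.
\end{definition}

Suppose that $g_i \rightarrow g$ weakly. If $P$ is a continuous pointwise function of the metric
with $|P(g)| \le C \Lambda^{5n}$ then $P(g_i) \rightarrow P(g)$ in $L^{10n}$, by uniform
integrability. We use this without further comment. For example,
$[Y]_{g_i} \rightarrow [Y]_g$ in $L^2$ for every smooth tensor $Y$ of rank at most three. Also,
$\bn g = P(g) [S]$, where $P(g)$ is invertible and $|P(g)| \le C \Lambda^3 w$. It follows that the
limit $g$ is admissible and that $[S_i] \rightarrow [S]$ weakly in $L^2$. Moreover,
\begin{equation} \label{2.1}
\| \bn g \|_{L^q} \le C (\sup w) \, \| \Lambda \|_{L^p}^3 \, \| [S] \|_{L^2}
\qquad \text{if} \quad \frac{1}{q} = \frac12 + \frac{3}{p}.
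\end{equation}
The notions in Definition \ref{def1} do not depend on the choice of $\bg$.

Along almost every coordinate line, an admissible metric is a path of finite length in the
symmetric space of inner products. Hence functions of $g$, such as $f$ and $b$, can be
differentiated by the chain rule. If $\{ \overline{e}_a \}$ is a smooth $\bg$-orthonormal frame then
$e_a = b \overline{e}_a$ is a $g$-orthonormal frame. We have
\[
b^{-1} \circ \nabla_X \circ b = \bn_X + b^{-1} (\bn_X b) + b^{-1} S_X b.
\]
In an eigenbasis of $\bg^{-1} g$, with eigenvalues $\lambda_a$, the $(a,c)$-entry of
$b^{-1} \bn_X b$ is
\[
- \frac{\sqrt{\lambda_a}}{\sqrt{\lambda_a} + \sqrt{\lambda_c}} \, (\bn_X g)(e_a, e_c).
\]
Therefore
\begin{equation} \label{2.2}
\left| b^{-1} \circ \nabla_X \circ b - \bn_X \right|_{\bg} \le C |S| \, |X|.
\end{equation}
In particular, an admissible metric satisfies Assumption \ref{ass1} in the frames $\{ e_a \}$.

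We identify half densities with densities by multiplying by $\sqrt{\bV}$, so that $\sqrt{\dvol_g}$
becomes $dm$. If $g$ is smooth then $R = \Div Z + \tr_g \Ric_{\bg} + S * S$, where
$Z^k = g^{ij} S^k_{ij} - g^{ik} S^j_{ji}$. Here $*$ denotes a universal contraction using $g$.
After integrating by parts, $\int_M \phi R \, dm$ becomes
\begin{equation} \label{2.3}
\cR_g(\phi) = \int_M \left( - d\phi(Z) + \phi \, {\mathfrak q}(S) + \phi \tr_g \Ric_{\bg} \right) dm,
\end{equation}
for a universal quadratic form ${\mathfrak q}$. If $g$ is admissible then (\ref{2.3}) makes sense for
$\phi$ in
\[
W_g = \left\{ \phi \in L^\infty \cap W^{1,1} \: : \: \int_M |d\phi|^2 \, dm < \infty \right\}.
\]
The restriction of $\cR_g$ to $C^\infty(M)$ is the distribution $\hR$. The formula for $\hR$ in
\cite{Lott25} is written with frames. Both formulas are continuous under strong convergence, so they
agree on strong limits of smooth metrics. The metrics $g_0$ of the introduction will be such limits.

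\begin{lemma} \label{lem1}
Suppose that $g_i \rightarrow g$ strongly, and that $\phi_i \in W_{g_i}$ have $\sup |\phi_i|$ and
$\int_M |d\phi_i|^2 \, dm_i$ bounded. Then a subsequence of $\{ \phi_i \}$ converges in measure to some
$\phi \in W_g$, and along it $\cR_{g_i}(\phi_i) \rightarrow \cR_g(\phi)$.
\end{lemma}
\begin{proof}
Since $|d\phi_i|_{\bg} \le \Lambda_i w_i |[d\phi_i]|$, the sequence is bounded in $W^{1,r}$ for some
$r > 1$. A subsequence converges in measure, and then $[d\phi_i] \rightarrow [d\phi]$ weakly in $L^2$.
As $[S_i]$ converges in norm, each term of (\ref{2.3}) converges.
\end{proof}

\subsection{Ricci flows} \label{subsect2.2}

\begin{definition} \label{def2}
An \emph{$\epsilon$-flow} is a smooth Ricci flow $g(t)$ on $M$, defined for $t \in (0,1]$, with
\[
|\Rm| \le \epsilon/t, \qquad \inj(M, g(t)) \ge \sqrt{t}, \qquad R \ge - \epsilon.
\]
\end{definition}

By Shi's estimates \cite{Shi}, the first condition gives
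$|\nabla^k \Rm| \le C(n,k) \, \epsilon \, t^{-1-k/2}$. If an $\epsilon$-flow is restricted to $(0,T]$ and
parabolically rescaled to $(0,1]$ then the result is again an $\epsilon$-flow. We use two known sources
of $\epsilon$-flows.

\medskip
\noindent {\bf (A)} Given $\epsilon > 0$, there is some $\delta = \delta(n, \epsilon) > 0$ so that the Ricci
flow of a smooth metric satisfying (\ref{1.1}) exists on $[0,1]$ and is an $\epsilon$-flow. This is a form
of Perelman's pseudolocality theorem; see \cite[Section 10]{Perelman} and \cite[Section 3]{LNN}.

\medskip
\noindent {\bf (B)} Let $g$ be a continuous metric. For a suitable smooth background, there is a
Ricci--DeTurck flow $\widetilde{g}(t)$, $t \in (0,T]$, that converges uniformly to $g$ as
$t \rightarrow 0$, and has the following property. If smooth metrics $g_i$ converge uniformly to $g$ then
for large $i$, their Ricci--DeTurck flows $\widetilde{g}_i(t)$ exist on $[0,T]$. They converge to
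$\widetilde{g}(t)$ uniformly on $M \times (0,T]$, and their $k$-th spatial derivatives are $O(t^{-k/2})$,
uniformly in $i$. The metric $\widetilde{g}_i(t)$ is isometric to the time-$t$ metric $g_i(t)$ of the Ricci
flow of $g_i$. See \cite{Simon}, \cite{KL} and \cite[Section 3]{BG}.

\medskip
We write $\Box = \partial_t - \triangle$, and let $\nabla_t$ be the metric compatible time derivative,
given on vector fields by $\nabla_t X = \partial_t X - \Ric(X)$. Quantities associated to $g(t)$ are written
$dV_t$, $dm_t$, $S(t)$, and so on. Note that $\partial_t f = - R$.

Let $u = e^{- \ell}$ be the conjugate heat kernel based at $(x, t_1)$. Then $\int_M u \, dV_t = 1$, and
$\frac{d}{dt} \int_M Y u \, dV_t = \int_M (\Box Y) u \, dV_t$ for any function $Y$. Perelman's functional
${\mathcal F} = \int_M (R + |\nabla \ell|^2) u \, dV_t$ satisfies \cite[Section 1]{Perelman}
\begin{equation} \label{2.4}
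\frac{d{\mathcal F}}{dt} = 2 \int_M |\Ric + \nabla^2 \ell|^2 \, u \, dV_t, \qquad
{\mathcal F}(t) \le \frac{n}{2(t_1 - t)}.
\end{equation}

\section{The basic inequality} \label{sect3}

In this section we prove the almost monotonicity of the total scalar curvature, taken with respect
to a half density. We allow a general weight, so that the result can later be localized. No lower
bound on $R$ is needed here.

Let $g(t)$, $t \in (0,T]$, be a Ricci flow and let $F$ be a smooth solution of $\partial_t F = - R$.
Suppose that
\begin{equation} \label{3.1}
|\Rm| \le \epsilon/t \: \text{ on } (0,T], \qquad
T^{1/2} |\nabla F| + T |\nabla^2 F| \le \epsilon \: \text{ at time } T.
\end{equation}
Put
\[
d\mu_t = e^{-F/2} \, dV_t, \qquad E = R + \triangle F, \qquad Q = E^2 + |\nabla F|^4, \qquad
\Sigma = \nabla^{g(t)} - \nabla^{g(T)}.
\]
From the variation formulas for the connection and the Laplacian,
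\begin{align} \label{3.2}
\nabla_t \nabla F & = - \nabla R + \Ric * \nabla F, &
\nabla_t \nabla^2 F & = - \nabla^2 R + \nabla \Ric * \nabla F + \Ric * \nabla^2 F, \\
\nabla_t \Sigma & = g * \nabla \Ric + \Ric * \Sigma, &
\nabla_t \nabla \Sigma & = g * \nabla^2 \Ric + \nabla \Ric * \Sigma + \Ric * \nabla \Sigma, \notag
\end{align}
and
\begin{equation} \label{3.3}
\partial_t E = \left( \triangle R + 2 |\Ric|^2 \right) +
\left( 2 \langle \Ric, \nabla^2 F \rangle - \triangle R \right)
= 2 \langle \Ric, \Ric + \nabla^2 F \rangle.
\end{equation}

\begin{lemma} \label{lem2}
If (\ref{3.1}) holds and $\epsilon$ is small then on $(0,T]$,
\begin{gather}
t^{1/2} \left( |\nabla F| + |\Sigma| \right) + t \left( |\nabla^2 F| + |\nabla \Sigma| \right)
\le C \epsilon, \label{3.4} \\
t |\partial_t E| + t \left| \partial_t |\nabla F|^2 \right| \le
C \epsilon \left( |\Ric| + t^{1/2} |\nabla R| \right). \label{3.5}
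\end{gather}
\end{lemma}
\begin{proof}
Suppose that $y \ge 0$ satisfies $|y^\prime| \le C \epsilon (t^{-1} y + t^{-1-a})$ and
$y(T) \le \epsilon T^{-a}$, where $a \in \{ \frac12, 1 \}$. If $C \epsilon \le \frac14$ then Gronwall's
inequality, applied backward from $T$, gives $y \le C^\prime \epsilon t^{-a}$. By (\ref{3.2}) and Shi's
estimates, this applies to $|\nabla F|$ and $|\Sigma|$ with $a = \frac12$. It then applies to
$|\nabla^2 F|$ and $|\nabla \Sigma|$ with $a = 1$. This proves (\ref{3.4}). Equation (\ref{3.5}) follows
from (\ref{3.2}), (\ref{3.3}) and (\ref{3.4}).
\end{proof}

\begin{proposition} \label{prop1}
There is some $\epsilon_0 = \epsilon_0(n) > 0$ so that if (\ref{3.1}) holds with $\epsilon = \epsilon_0$
then for all $s \in (0,T)$,
\begin{equation} \label{3.6}
\int_M \left( R + c |\Sigma|^2 \right) d\mu_s + c \int_s^T \int_M \left( |\Ric|^2 + Q \right) d\mu_t \, dt
\: \le \: \int_M \left( R + C T Q \right) d\mu_T.
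\end{equation}
\end{proposition}
\begin{proof}
The hypothesis (\ref{3.1}) is preserved if we replace $t$ by $t-s$ and $T$ by $T-s$. Hence we can
assume that the flow is smooth on $[0,T]$ and that $s = 0$. Write
\[
\| Y \|^2 = \int_0^T \int_M |Y|^2 \, d\mu_t \, dt, \qquad A = \| \Ric \|^2, \qquad
B = T \int_M Q \, d\mu_T.
\]

We start with two general formulas. As $\partial_t \, d\mu = - \frac12 R \, d\mu$, integration by parts shows
that for any function $Y$,
\begin{equation} \label{3.7}
\frac{d}{dt} \int_M Y \, d\mu = \int_M (\Box Y + H Y) \, d\mu, \qquad
H = - \frac12 E + \frac14 |\nabla F|^2.
\end{equation}
Here $H^2 \le Q$, and $|H| \le C \epsilon/t$ by (\ref{3.4}). Next, for any tensor $Y$,
\[
\frac{d}{dt} \left( t \int_M |Y|^2 \, d\mu \right) \ge
\int_M \left( (1 - C \epsilon) |Y|^2 - 2 t |Y| |\nabla_t Y| \right) d\mu.
\]
Integrating in time gives the Hardy inequality
\begin{equation} \label{3.8}
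\| Y \|^2 \le C T \int_M |Y|^2 \, d\mu_T + C \| t \nabla_t Y \|^2.
\end{equation}

The Ricci tensor satisfies $(\nabla_t - \triangle) \Ric = \Rm * \Ric$ and
$(\nabla_t - \triangle) \nabla \Ric = \Rm * \nabla \Ric + \nabla \Rm * \Ric$. Hence
\begin{align*}
\Box \left( t |\Ric|^2 \right) & \le C |\Ric|^2 - 2 t |\nabla \Ric|^2, \\
\Box \left( t^2 |\nabla \Ric|^2 \right) & \le C |\Ric|^2 + C t |\nabla \Ric|^2 - 2 t^2 |\nabla^2 \Ric|^2.
\end{align*}
Inserting these in turn into (\ref{3.7}) gives
\begin{equation} \label{3.9}
\| t^{1/2} \nabla \Ric \|^2 + \| t \nabla^2 \Ric \|^2 \le C A.
\end{equation}
We apply (\ref{3.8}) to $E$ and to $|\nabla F|^2$. By (\ref{3.5}) and (\ref{3.9}),
\begin{equation} \label{3.10}
\int_0^T \int_M Q \, d\mu_t \, dt \le C B + C \epsilon^2 A.
\end{equation}

Taking $Y = R$ in (\ref{3.7}), we obtain
\begin{equation} \label{3.11}
\frac{d}{dt} \int_M R \, d\mu = \int_M \left( 2 |\Ric|^2 + H R \right) d\mu \ge
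\int_M \left( |\Ric|^2 - C Q \right) d\mu.
\end{equation}
If $\epsilon$ is small then (\ref{3.10}) and (\ref{3.11}) give
\begin{equation} \label{3.12}
\int_M R \, d\mu_0 + \frac12 A \le \int_M R \, d\mu_T + C B.
\end{equation}

It remains to estimate $\Sigma$, which vanishes at time $T$. By (\ref{3.2}) and (\ref{3.4}),
\[
t |\nabla_t \nabla \Sigma| + t \left| \partial_t |\Sigma|^2 \right| \le
C \left( |\Ric| + t^{1/2} |\nabla \Ric| + t |\nabla^2 \Ric| \right).
\]
Then (\ref{3.8}) and (\ref{3.9}) give $\| \nabla \Sigma \|^2 + \| \, |\Sigma|^2 \|^2 \le C A$. In the time
derivative of $\int_M |\Sigma|^2 \, d\mu$, we integrate the term $\Sigma * \nabla \Ric$ by parts. The result is
\[
\left| \frac{d}{dt} \int_M |\Sigma|^2 \, d\mu \right| \le
C \int_M |\Ric| \left( |\nabla \Sigma| + |\Sigma|^2 + |\nabla F|^2 \right) d\mu.
\]
Therefore
\begin{equation} \label{3.13}
\int_M |\Sigma|^2 \, d\mu_0 \le C (A + B).
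\end{equation}
The proposition follows by adding small multiples of (\ref{3.10}) and (\ref{3.13}) to (\ref{3.12}).
\end{proof}

\section{Scalar curvature measure} \label{sect4}

In this section we show that an $\epsilon$-flow has an admissible initial metric, to which it converges
strongly. We deduce that the scalar curvature of the initial metric is a measure, with the same lower
bounds as the scalar curvature of the flow.

Fix $p \ge p_0$. From now on $\epsilon$ is sufficiently small in terms of $n$ and $p$; in particular it is
much smaller than $\epsilon_0$. Let $g(t)$ be an $\epsilon$-flow. We take $\bg = g(1)$, so that
$f = \int_t^1 R \ge - \epsilon$ and $w \le e^{\epsilon/4}$. Define functions on $M$ by
\[
I = \int_0^1 |\Ric|^2 \, dt, \qquad L_t = \exp \int_0^t |\Ric| \, dt^\prime.
\]
Bounds of the type (\ref{4.3}) below are due to Lee, Naber and Neumayer \cite{LNN}. Here they come from
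Proposition \ref{prop1}.

\begin{proposition} \label{prop2}
For all $t \in (0,1]$ and $x \in M$,
\begin{align}
\int_M \left( |R| + |S|^2 \right) dm_t & \le C \epsilon \vol(M, \bg), \label{4.1} \\
\int_M \left( I + L_1^p \right) \bV & \le C(n,p) \vol(M, \bg), \label{4.2} \\
\int_{B_{g(t)}(x, \sqrt{t})} L_t^p \, dV_t & \le C(n,p) \, t^{n/2}. \label{4.3}
\end{align}
\end{proposition}
\begin{proof}
Let $F$ be any function allowed in Proposition \ref{prop1} with $T = 1$. Then
$\int_M R \, d\mu_s \le C \mu_1(M)$ for all $s$. Since
$\frac{d}{dt} \mu_t(M) = - \frac12 \int_M R \, d\mu_t$, it follows that $\mu_s(M) \le C \mu_1(M)$.
As $R \ge - \epsilon$, we have $\int_M |R| \, d\mu_s \le \int_M R \, d\mu_s + C \epsilon \mu_1(M)$.
If $F = f$ then the right-hand side of (\ref{3.6}) is at most $C \epsilon \vol(M, \bg)$. This gives
(\ref{4.1}).

For general $F$ we have $d\mu_t \ge e^{- \epsilon/2} d\mu_1$, so (\ref{3.6}) gives
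$\int_M I \, d\mu_1 \le C \mu_1(M)$. For any $s \in (0,1]$,
\[
\log L_1 \le \sqrt{s I} + C \epsilon \log (1/s).
\]
Taking $s = (1+I)^{-1}$ shows that $L_1 \le e (1+I)^{C \epsilon}$. Hence if $C \epsilon p \le 1$ then
\begin{equation} \label{4.4}
\int_M \left( I + L_1^p \right) d\mu_1 \le C(n,p) \, \mu_1(M).
\end{equation}
When $F = f$, this is (\ref{4.2}).

By rescaling, it is enough to prove (\ref{4.3}) when $t = 1$. Since $\bg$ has bounded geometry, there is a
smooth function $\widetilde{d}$ with
$|\widetilde{d} - d_{\bg}(x, \cdot)| + |\bn \widetilde{d}|_{\bg} + |\bn^2 \widetilde{d}|_{\bg} \le C$.
Take $F(1) = a \widetilde{d}$, where $a = a(n) > 0$ is small enough for Proposition \ref{prop1} to apply.
Balls in $(M, \bg)$ have volume growth rate at most $C \sqrt{\epsilon}$, which we can assume to be less than
$a/4$. Then $\mu_1(M) \le C$, and (\ref{4.3}) follows from (\ref{4.4}).
\end{proof}

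At a point where $I$ is finite, the limit $g_0 = \lim_{t \rightarrow 0} g(t)$ exists and
\begin{equation} \label{4.5}
L_t^{-2} g(t) \le g_0 \le L_t^2 g(t), \qquad \log L_t \le \sqrt{t I}.
\end{equation}
We call $g_0$ the \emph{initial metric} of the flow. Since $\Lambda_{g(t)} \le L_1$, Proposition \ref{prop2}
shows that $g(t)$ converges weakly to $g_0$. In particular, $g_0$ is admissible.

\begin{proposition} \label{prop3}
As $t \rightarrow 0$, the metrics $g(t)$ converge strongly to $g_0$. The scalar curvature $\hR$ of $g_0$ is a
Radon measure, and is the weak limit of the measures $R \, dm_t$.
\end{proposition}
\begin{proof}
For later use, we include a smooth function $\phi > 0$ on $M$. Put $F = f - 2 \log \phi$, so that
$d\mu_t = \phi \, dm_t$, and write $Q_\phi$ for the corresponding function $Q$. By Lemma \ref{lem2},
\[
t^{1/2} \left( |\nabla f| + |S| \right) + t |\nabla^2 f| \le C \epsilon.
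\]
Since $\Lambda_{g(t)} \le t^{- C \epsilon}$, it follows that
$t^{1/2} |\nabla \log \phi| + t |\nabla^2 \log \phi| \rightarrow 0$ uniformly as $t \rightarrow 0$. Hence
for small $T$, the hypothesis of Proposition \ref{prop1} holds with strict inequality. For $s < T$ we get
\begin{equation} \label{4.6}
\int_M \phi \left( R + c |S(s) - S(T)|^2 \right) dm_s \le \int_M \phi \left( R + C T Q_\phi \right) dm_T.
\end{equation}
Proposition \ref{prop1} also shows that $\int_M \phi (|\Ric|^2 + Q_\phi) \, dm_t$ is integrable near $t = 0$.
Consequently, there is a sequence $T_k \rightarrow 0$ with
\begin{equation} \label{4.7}
\lim_{k \rightarrow \infty} T_k \int_M \phi \, Q_\phi \, dm_{T_k} = 0.
\end{equation}
By the equality in (\ref{3.11}), $\int_M \phi R \, dm_t$ has a finite limit as $t \rightarrow 0$.

Now take $\phi = 1$. From (\ref{4.6}) and (\ref{4.7}),
\[
\lim_{k \rightarrow \infty} \limsup_{s \rightarrow 0}
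\left\| [S(s)]_{g(s)} - [S(T_k)]_{g(s)} \right\|_{L^2} = 0.
\]
For fixed $k$, the tensor $[S(T_k)]_{g(s)}$ converges in $L^2$ as $s \rightarrow 0$. Hence $[S(s)]_{g(s)}$ is
Cauchy in $L^2$, which is the strong convergence. By Lemma \ref{lem1}, $R \, dm_t \rightarrow \hR$ as
distributions. The total variations are bounded by (\ref{4.1}), so the proposition follows.
\end{proof}

To use test functions that are not smooth, we need a density result. Its proof is the usual one for
Muckenhoupt weights, with the balls of $g(t)$ of radius $\sqrt{t}$ in place of Euclidean balls.

\begin{lemma} \label{lem3}
Given $\phi \in W_{g_0}$, there are smooth functions $\phi_t$ that converge to $\phi$ in measure as
$t \rightarrow 0$, with $\inf \phi \le \phi_t \le \sup \phi$ and with
$\int_M |d\phi_t|_{g_0}^2 \, dm_0$ bounded.
\end{lemma}
\begin{proof}
Put $r = \sqrt{t}/10$. Let $\{ x_j \}$ be a maximal $r$-separated set in $(M, g(t))$. Let $B_j$ and
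$B_j^\prime$ be the $g(t)$-balls around $x_j$ of radii $2r$ and $10r$. The $B_j^\prime$ have bounded overlap.
Let $\{ \chi_j \}$ be a partition of unity subordinate to $\{ B_j \}$ with $|d\chi_j|_{g(t)} \le C/r$. Put
$\phi_t = \sum_j a_j \chi_j$, where $a_j$ is the $dV_t$-average of $\phi$ on $B_j$. The Poincar\'e inequality
gives
\[
\sup_{B_j} |d\phi_t|_{g(t)} \le C r^{-n} \int_{B_j^\prime} |d\phi|_{g(t)} \, dV_t, \qquad
\int_M |\phi_t - \phi| \, dV_t \le C r \int_M |d\phi|_{g(t)} \, dV_t.
\]
The last integral is bounded, by (\ref{4.2}) and H\"older's inequality. Thus $\phi_t \rightarrow \phi$ in $L^1$.

By (\ref{3.4}), the function $w(t)$ is comparable on $B_j^\prime$ to a constant $w_j$. Also,
$L_t^{-n} dm_t \le dm_0 \le L_t^n dm_t$. Using (\ref{4.5}), the Cauchy--Schwarz inequality and (\ref{4.3}), we get
\begin{align*}
\int_{B_j} |d\phi_t|_{g_0}^2 \, dm_0 & \le
C w_j^2 r^{-n} \left( \int_{B_j^\prime} |d\phi|_{g(t)} \, dV_t \right)^2 \\
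& \le C w_j^2 r^{-n} \int_{B_j^\prime} L_t^{n+2} \, dV_t \int_{B_j^\prime} |d\phi|_{g_0}^2 L_t^{-n} \, dV_t
\: \le \: C \int_{B_j^\prime} |d\phi|_{g_0}^2 \, dm_0.
\end{align*}
Summing over $j$ proves the lemma.
\end{proof}

For initial metrics that are assumed to have high Sobolev regularity, the preservation of distributional
lower bounds under Ricci flow is studied in \cite{JSZ,LLS}. As in \cite{JSZ}, we test against a
solution of the conjugate heat equation.

\begin{proposition} \label{prop4}
Given $\kappa \in \R$, we have $\hR \ge \kappa \, dm_0$ if and only if $R_{g(t)} \ge \kappa$ for all
$t \in (0,1]$.
\end{proposition}
\begin{proof}
One direction follows from Proposition \ref{prop3}. Suppose that $\hR \ge \kappa \, dm_0$. We can assume that
$\kappa \ge - \epsilon$. By Lemmas \ref{lem1} and \ref{lem3}, we have
$\cR_{g_0}(\phi) \ge \kappa \int_M \phi \, dm_0$ for all nonnegative $\phi \in W_{g_0}$.

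Let $u$ be the conjugate heat kernel based at $(x, t_1)$. For $t \le t_1/2$, the maximum principle shows that
$u$ is uniformly bounded, and (\ref{2.4}) shows that $\int_M u^{-1} |du|^2 \, dV_t$ is uniformly bounded. Given
$k > 0$, put $\phi_t = \min(u w^{-2}, k)$. Then
\[
\int_M |d\phi_t|^2 \, dm_t \le 2k \int_M \frac{|du|^2}{u} \, dV_t + k^2 \int_M |df|^2 \, dm_t,
\]
which is bounded as $t \rightarrow 0$. Since $\Box R \ge 0$ and $R + \epsilon \ge 0$,
\[
R(x, t_1) + \epsilon \ge \int_M (R + \epsilon) u \, dV_t \ge \int_M (R + \epsilon) \phi_t \, dm_t.
\]
By Proposition \ref{prop3} and Lemma \ref{lem1}, along a sequence of times tending to zero the $\phi_t$ converge
to some $\phi \in W_{g_0}$, and the right-hand side converges to
$\cR_{g_0}(\phi) + \epsilon \int_M \phi \, dm_0$. Thus
$R(x, t_1) + \epsilon \ge (\kappa + \epsilon) \int_M \phi \, dm_0$. Finally,
\[
0 \le 1 - \int_M \phi_t \, dm_t = \int_M (u - k w^2)_+ \, dV_t \le \frac{1}{k} \int_M u^2 w^{-2} \, dV_t,
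\]
and the last integral is bounded by (\ref{4.2}). Taking $k \rightarrow \infty$ gives $R(x, t_1) \ge \kappa$.
\end{proof}

\section{Locality} \label{sect5}

In this section we show that the scalar curvature of an admissible metric is invariant under local
isometries that are only Sobolev regular. Formally, $\cR_g(\phi)$ is $\int_M \phi w^2 R \, dV$, so
(\ref{5.1}) below says that the two metrics have the same $R \, dV$. The proof uses the Bochner formula to
express curvature through first derivatives of vector fields, as in \cite{Lott16}.

We say that a metric is \emph{Geroch--Traschen} if it is $W^{1,2}$-regular and biLipschitz to a smooth metric.
Such a metric is admissible.

\begin{lemma} \label{lem4}
Let $\alpha$ be a bounded $1$-form on an open set with a Geroch--Traschen metric. If $d\alpha$ and
$d \star \alpha$ are in $L^2$ then $\alpha \in W^{1,2}_{loc}$.
\end{lemma}
\begin{proof}
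We can assume that $\alpha$ has compact support in a chart. Put $a^{ij} = \sqrt{|g|} g^{ij}$, so that
$\partial_i (a^{ij} \alpha_j) \in L^2$. Let $\beta$ be a mollification of $\alpha$. Then $d\beta$ is bounded in
$L^2$, independently of the mollification parameter. Since $a \in W^{1,2}$ and $\alpha \in L^\infty$, the
commutator estimate \cite[Lemma II.1]{DL} shows that $a^{ij} \partial_i \beta_j$ is also bounded in $L^2$.
With constants depending on the ellipticity of $a$, two integrations by parts give
\[
\left| \int a^{ij} a^{kl} \left( \partial_i \beta_j \, \partial_k \beta_l -
\partial_k \beta_j \, \partial_i \beta_l \right) dx \right| \le
C \| \partial a \|_{L^2} \| \beta \|_{L^\infty} \| \partial \beta \|_{L^2}.
\]
Pointwise, $a^{ij} a^{kl} \partial_k \beta_j \, \partial_i \beta_l \ge c |\partial \beta|^2 - C |d\beta|^2$.
Hence $\partial \beta$ is bounded in $L^2$.
\end{proof}

\begin{proposition} \label{prop5}
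For $j = 1,2$, let $g_j$ be an admissible metric on $M_j$, with background $\bg_j$ and weight $w_j$. Let
$\Phi : U_1 \rightarrow U_2$ be a homeomorphism of open subsets, with $\Phi^{\pm 1} \in W^{1,p}_{loc}$ for all
$p < \infty$ and $\Phi^* g_2 = g_1$. Use $\Phi$ to identify functions on $U_1$ and $U_2$. Then for all
$\phi \in C^\infty_c(U_1)$,
\begin{equation} \label{5.1}
\cR_{g_1}(\phi w_2^2) = \cR_{g_2}(\phi w_1^2).
\end{equation}
\end{proposition}
\begin{proof}
Composition with $\Phi^{\pm 1}$ sends $L^r_{loc}$ to $L^{r^\prime}_{loc}$, and $W^{1,r}_{loc}$ to
$W^{1,r^\prime}_{loc}$, whenever $r^\prime < r$. By approximation, the chain rule holds and pullback commutes with
$d$. As $|d\phi|$ and $|dw_j|$ are in $L^2(dV)$, both sides of (\ref{5.1}) are defined. Using a partition of unity,
we can assume that the $U_j$ are connected and lie in charts. The Jacobian of $\Phi$ then has one sign, so
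$\Phi$ preserves the Hodge star up to a constant sign.

We first reduce to Geroch--Traschen metrics. The function
$\sigma_j = \log (\tr_{\bg_j} g_j + \tr_{g_j} \bg_j)$ satisfies $|d\sigma_j| \le C |S_j|$. Let
$\zeta : \R \rightarrow [0,1]$ be smooth, equal to one on $(- \infty, 0]$ and to zero on $[1, \infty)$. Given $k$,
put $\chi_j = \zeta(\sigma_j - k)$ and
\[
h_j = \zeta(\sigma_j - k - 1) \, g_j + \left( 1 - \zeta(\sigma_j - k - 1) \right) \bg_j.
\]
Then $h_j$ is Geroch--Traschen and equals $g_j$ where $\chi_j \neq 0$. Put $v = \chi_1 \chi_2$ and
$v^\prime = v \phi w_1^2 w_2^2$. On the set where $v \neq 0$, the metrics $g_j$ and $\bg_j$ are all uniformly
equivalent. Hence $v$ and $v^\prime$ are bounded $W^{1,2}$-functions on both $U_1$ and $U_2$.

Let $\{ e_a \}$ be the frame of Subsection \ref{subsect2.1} for $h_2$, with dual coframe $\{ \tau^a \}$. On $U_2$,
the forms $v \tau^a$ and $v^\prime \tau^a$, along with their Hodge duals, are in $L^\infty \cap W^{1,2}$. They and
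their derivatives vanish almost everywhere on $\{ v = 0 \}$. Their pullbacks therefore satisfy the hypotheses of
Lemma \ref{lem4} for $h_1$. It follows that $X_a = v^\prime e_a$ and $Y_a = v e_a$ are in
$L^\infty \cap W^{1,2}_{loc}$ on both $U_1$ and $U_2$.

For a smooth metric and smooth vector fields, one of which has compact support,
\[
\int \left( \Div X \, \Div Y - \nabla_i X^l \, \nabla_l Y^i \right) dV = \int \Ric(X,Y) \, dV.
\]
After one integration by parts, the right-hand side involves only the metric, the tensor $X \otimes Y$ and their
first derivatives. In this form, the identity extends by mollification to Geroch--Traschen metrics and vector
fields in $L^\infty \cap W^{1,2}$. Since $\sum_a X_a \otimes Y_a = v v^\prime h_j^{-1}$, we obtain
\begin{equation} \label{5.2}
\sum_a \int_{U_j} \left( \Div X_a \, \Div Y_a - \nabla_i X_a^l \, \nabla_l Y_a^i \right) dV =
\cR_{g_j} \left( v v^\prime w_j^{-2} \right).
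\end{equation}
On $\{ v \neq 0 \}$, the Koszul formula expresses $\nabla X_a$ and $\nabla Y_a$ in terms of the exterior derivatives
of $v \tau^a$, $v$ and $v^\prime$. On $\{ v = 0 \}$ they vanish almost everywhere. Hence the left-hand side of
(\ref{5.2}) is the same for $j = 1$ and $j = 2$, so
\[
\cR_{g_1}(v^2 \phi w_2^2) = \cR_{g_2}(v^2 \phi w_1^2).
\]
As $k \rightarrow \infty$, we have $v \rightarrow 1$ in measure, while $\int w_j^2 |d\chi_j|^2 \, dV$ stays bounded.
Since the $w_j$ are bounded, Lemma \ref{lem1} applies to both sides and gives (\ref{5.1}).
\end{proof}

\section{Continuous metrics} \label{sect6}

In this section we prove Theorem \ref{thm1}. Let $g_i$ be smooth metrics, with a common lower scalar curvature
bound, that converge uniformly to $g$. We use the notation of (B).

As $(i,t) \rightarrow (\infty, 0)$, the metrics $\widetilde{g}_i(t)$ converge uniformly to $g$. Their oscillation on
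coordinate balls of radius $O(\sqrt{t})$ therefore tends to zero. Interpolating with the derivative bounds in (B)
shows that their first and second derivatives are $o(t^{-1/2})$ and $o(t^{-1})$, respectively. Hence for each
$\epsilon > 0$ there is some $T_\epsilon > 0$ so that for large $i$, the Ricci flow $g_i(t)$ on $(0, T_\epsilon]$
rescales to an $\epsilon$-flow.

Choose $\epsilon$ as in Section \ref{sect4} for $p = p_0$, and rescale so that $T_\epsilon = 1$. Let $\Phi_i$ be
diffeomorphisms with $\Phi_i^* g_i(1) = \widetilde{g}_i(1)$. These metrics converge smoothly. By Shi's estimates, a
subsequence of the flows $\Phi_i^* g_i(t)$ converges smoothly on compact subsets of $M \times (0,1]$ to an
$\epsilon$-flow $g(t)$. Let $g_0$ be its initial metric. By (\ref{4.2}) and (\ref{4.5}), the convergence
$\Phi_i^* g_i(t) \rightarrow \Phi_i^* g_i$ in measure, as $t \rightarrow 0$, is uniform in $i$. Hence
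$\Phi_i^* g_i \rightarrow g_0$ in measure.

Let $\Lambda_i$ be the function $\Lambda$ for $\Phi_i^* g_i$. Given $p < \infty$, we can apply (\ref{4.2}) on
$(0, T_{\epsilon^\prime}]$ for a small $\epsilon^\prime$, and the curvature is uniformly bounded on
$[T_{\epsilon^\prime}, 1]$. Thus $\{ \Lambda_i \}$ is bounded in every $L^p$. The function $\Lambda$ for $g_0$ is then
in every $L^p$. Together with (\ref{2.1}) and Proposition \ref{prop3}, this proves statements (1) and (2) for $g_0$.

Next we construct $\Phi$. With constants independent of $i$, we have $|d\Phi_i| \le C \Lambda_i$ and
$|d\Phi_i^{-1}| \circ \Phi_i \le C \Lambda_i$. The Jacobian of $\Phi_i$ is at most $C \Lambda_i^n$. Hence
$\{ \Phi_i \}$ and $\{ \Phi_i^{-1} \}$ are bounded in every $W^{1,p}$. After passing to a subsequence, they converge
uniformly, and weakly in every $W^{1,p}$, to a homeomorphism $\Phi$ and its inverse. Let $X$ be a smooth vector field
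and let $\phi \ge 0$ be continuous. By weak lower semicontinuity,
\[
\int_M \phi \, (\Phi^* g)(X,X) \, \bV \le \lim_{i \rightarrow \infty} \int_M \phi \, (\Phi_i^* g_i)(X,X) \, \bV =
\int_M \phi \, g_0(X,X) \, \bV.
\]
Thus $\Phi^* g \le g_0$. By the area formula, the total volume of $\Phi^* g$ is
$\vol(M,g) = \lim_i \vol(M, g_i) = \vol(M, g_0)$. Therefore $\Phi^* g = g_0$ almost everywhere.

By (B) and the maximum principle, $g$ has scalar curvature at least $\kappa$ in the $C^0$ sense if and only if
$R_{\widetilde{g}(t)} \ge \kappa$ for all $t \in (0,1]$. Also,
\[
\min R_{\widetilde{g}(t)} = \lim_{i \rightarrow \infty} \min R_{g_i(t)} = \min R_{g(t)}.
\]
Hence statement (3) follows from Proposition \ref{prop4}.

Suppose that $g^\prime$ is another metric as in Theorem \ref{thm1}, with homeomorphism $\Phi^\prime$, and that
$g^\prime = g$ on an open set $U$. Then Proposition \ref{prop5} applies to $(\Phi^\prime)^{-1} \circ \Phi$ on
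$\Phi^{-1}(U)$. This includes the case when $g^\prime = g$ and only the choices differ. Suppose instead that $g$ is
$W^{1,2}$-regular on $U$. Near any compact subset of $U$, it agrees with a Geroch--Traschen metric on $M$. Then
(\ref{5.1}) says that for $\phi \in C^\infty_c(\Phi^{-1}(U))$,
\[
\int_M \phi \, \hR = \left\langle R_g \dvol_g, \, (\phi w^2) \circ \Phi^{-1} \right\rangle.
\]
The right-hand side is the distributional scalar curvature of \cite{GT,LL}, evaluated on a bounded
$W^{1,2}$-function. If $g$ is smooth on $U$ then $\hR = (R_g \circ \Phi) \, dm_0$ on $\Phi^{-1}(U)$. This proves
statement (4), and Theorem \ref{thm1}. \qed

\section{Entropy bounds} \label{sect7}

In this section we prove Theorems \ref{thm2} and \ref{thm3}, and give an application to stability.

Theorem \ref{thm2} follows from (A) by letting $t \rightarrow 0$ in (\ref{4.1}).

\begin{proof}[Proof of Theorem \ref{thm3}]
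Choose $p \ge p_0$ with $\frac12 + \frac3p \le \frac1q$. Choose $\epsilon$ as in Section \ref{sect4} and $\delta$ as in
(A). The time-one metrics $g_i(1)$ have uniformly bounded geometry and volume, and hence uniformly bounded diameter. By
Hamilton's compactness theorem \cite{Hamilton}, after passing to a subsequence and applying diffeomorphisms, the flows
$g_i(t)$ live on one manifold $M$ and converge smoothly on compact subsets of $M \times (0,1]$ to an $\epsilon$-flow
$g(t)$. Let $g_0$ be its initial metric. It is admissible, and $\hR$ is a measure by Proposition \ref{prop3}. We use
$\bg = g(1)$ as the background for all of the metrics.

As in Section \ref{sect6}, $g_i \rightarrow g_0$ in measure. By Proposition \ref{prop2}, the convergence is weak in the
sense of Definition \ref{def1}. By (\ref{2.1}), it is weak in $W^{1,q}$. After passing to a further subsequence, there are
weak limits of measures
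\begin{equation} \label{7.1}
\rho = \lim_{i \rightarrow \infty} R_{g_i} \, dm_{g_i}, \qquad
\theta = \lim_{i \rightarrow \infty} \left| [S_{g_i}]_{g_i} - [S_{g_0}]_{g_0} \right|^2 \bV.
\end{equation}
In (\ref{2.3}), the first and third terms are continuous under weak convergence. The second term is a fixed quadratic form
in $[S]$. Hence $|\hR - \rho| \le C \theta$.

For the other inequality, let $\phi > 0$ be smooth and let $T$ be small. For large $i$, the hypothesis of Proposition
\ref{prop1} holds at time $T$ for the $i$-th flow and the function $f_{g_i(t)} - 2 \log \phi$. Thus (\ref{4.6}) holds for
this flow. We take $s = 0$ and let $i \rightarrow \infty$. The tensors $[S_{g_i(T)}]_{g_i}$ converge in $L^2$, while
$[S_{g_i}]_{g_i}$ converges weakly to $[S_{g_0}]_{g_0}$. Therefore
\[
\int_M \phi \, d\rho + c \int_M \phi \, d\theta \le \int_M \phi \left( R + C T Q_\phi \right) dm_T,
\]
where the right-hand side refers to the limit flow. Take $T = T_k$ as in (\ref{4.7}). By Proposition \ref{prop3}, the
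right-hand side converges to $\int_M \phi \, \hR$ as $k \rightarrow \infty$. This proves (\ref{1.2}).
\end{proof}

For tori, the next result was proved in \cite{LNN} with $d_p$-convergence in place of $W^{1,q}$-convergence.

\begin{corollary} \label{cor1}
In Theorem \ref{thm3}, suppose that the manifolds $M_i$ admit no metric of positive scalar curvature, and that
$\liminf_i \min R_{g_i} \ge 0$. Then $g_0$ is smooth and Ricci flat, and $g_i \rightarrow g_0$ in the norm of $W^{1,q}$.
\end{corollary}
\begin{proof}
The limit flow has $R \ge 0$. By the strong maximum principle it is Ricci flat, so $g_0 = \bg$ and $\hR = 0$. As
$\rho \ge 0$, equation (\ref{1.2}) gives $\theta = 0$. The corollary now follows from (\ref{2.1}).
\end{proof}

\section{A Hardy inequality for spinors} \label{sect8}

In this section we show that $|df|$ is controlled, as a multiplier on spinor fields, by the covariant derivative. This is
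what will allow us to truncate elements of the domain of $\hD$. The analogous statement for functions fails on a two
dimensional cone. For spinors it holds because their second derivatives see the Ricci tensor.

\begin{lemma} \label{lem5}
Let $g(t)$ be an $\epsilon$-flow that is smooth on $[0,1]$, with $\epsilon$ small. Let $K$ solve $\Box K = |\Rm|$ with
$K(0) = 0$. Then $0 \le K \le C \sqrt{\epsilon}$.
\end{lemma}
\begin{proof}
By rescaling, it is enough to estimate $K(x,1) = \int_0^1 \int_M |\Rm| \, u \, dV_t \, dt$, where $u = e^{- \ell}$ is the
conjugate heat kernel based at $(x,1)$. In this proof, write
$\langle Y \rangle = \int_0^{1/2} \int_M Y u \, dV_t \, dt$. We claim that $\langle |\Rm|^2 \rangle \le C$. Given this, we split
the time integral at $t = \epsilon$ and get $K(x,1) \le \sqrt{C \epsilon} + \epsilon \log(1/\epsilon)$, which proves the lemma.

Since $\Box R = 2 |\Ric|^2$ and $R \ge - \epsilon$, we have $\langle |\Ric|^2 \rangle \le C$. The inequality for
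$\Box (t |\Ric|^2)$ in the proof of Proposition \ref{prop1} then gives $\langle t |\nabla \Ric|^2 \rangle \le C$. From
(\ref{2.4}) and ${\mathcal F}(0) \ge - \epsilon$, we get $\langle |\nabla^2 \ell|^2 \rangle \le C$. As
\[
\int_M |\nabla \ell|^4 \, u \, dV = \int_M \Div \left( |\nabla \ell|^2 \nabla \ell \right) u \, dV \le
C \int_M |\nabla \ell|^2 |\nabla^2 \ell| \, u \, dV,
\]
it follows that $\langle |\nabla \ell|^4 \rangle \le C$.

The second Bianchi identity gives $\triangle \Rm = g * \nabla^2 \Ric + \Rm * \Rm$. Pairing with $u \Rm$ and integrating by
parts, we obtain
\[
\int_M |\nabla \Rm|^2 \, u \, dV \le
C \int_M \left( |\nabla \Ric|^2 + |\Rm|^2 |\nabla \ell|^2 + |\Rm|^3 \right) u \, dV.
\]
Since $t |\Rm| \le \epsilon$, this implies that
$\langle t |\nabla \Rm|^2 \rangle \le C + C \epsilon \langle |\Rm|^2 \rangle$. On the other hand,
$\Box (t |\Rm|^2) \ge \frac12 |\Rm|^2 - 2 t |\nabla \Rm|^2$, so
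$\langle |\Rm|^2 \rangle \le C + 4 \langle t |\nabla \Rm|^2 \rangle$. For small $\epsilon$, the claim follows.
\end{proof}

\begin{proposition} \label{prop6}
Let $g(t)$ be an $\epsilon$-flow on a spin manifold, with $\epsilon$ small, and take $\bg = g(1)$. If $0 < s \le \frac12$ then
for every smooth spinor field $\Psi$ on $(M, g(s))$,
\begin{equation} \label{8.1}
\int_M |df|^2 |\Psi|^2 \, dV_s \le C \int_M \left( |\nabla \Psi|^2 + |\Psi|^2 \right) dV_s.
\end{equation}
The same is true for $s = 0$ if the flow is smooth on $[0,1]$.
\end{proposition}
\begin{proof}
After translating time and rescaling by a bounded factor, we can assume that the flow is smooth on $[0,1]$ and that $s = 0$. Let
$N$ be the integral on the right-hand side of (\ref{8.1}). We write $\iint$ for integration over $M \times [0,1]$ against
$dV_t \, dt$. Extend $\Psi$ by the heat equation $\nabla_t \Psi = \triangle \Psi$. As $R \ge - \epsilon$, we have
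$\int_M |\Psi|^2 \, dV_t \le C N$ for all $t$.

Let $\Omega$ be the curvature of the connection $(\nabla, \nabla_t)$ over $M \times [0,1]$. On vector fields,
$\Omega_{ti}$ has matrix entries $\nabla_k R_{il} - \nabla_l R_{ik}$. By the contracted Bianchi identity, this equals
$\nabla_j \Omega_{ji}$. The same identity then holds on spinors. It cancels the terms of order zero in the commutator of
$\nabla_t - \triangle$ with $\nabla$, leaving
\[
(\nabla_t - \triangle) \nabla_i \Psi = - 2 \Omega_{ji} \nabla_j \Psi.
\]
Thus $v = |\nabla \Psi|^2$ satisfies $\Box v \le - 2 |\nabla^2 \Psi|^2 + C_0 |\Rm| v$ for some $C_0 = C_0(n)$.

We absorb the last term with a bounded weight, as in Uchiyama's proof of the Carleson embedding theorem. Put
$h = 1 + 4(C_0 + 1) K$. By Lemma \ref{lem5}, we can assume that $1 \le h \le 2$. We have
\[
\Box \left( v h^{-1/2} \right) = h^{-1/2} \left( \Box v - \frac{v \, \Box h}{2h} - \frac{3 v |\nabla h|^2}{4 h^2} +
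\frac{\langle \nabla v, \nabla h \rangle}{h} \right).
\]
The last term in parentheses is at most $\frac43 |\nabla^2 \Psi|^2 + \frac34 v h^{-2} |\nabla h|^2$. Hence
\[
\Box \left( v h^{-1/2} \right) \le - h^{-1/2} \left( \frac23 |\nabla^2 \Psi|^2 + |\Rm| v \right).
\]
The standard identity $\sum_j e_j \cdot \Omega_{ji} \Psi = \pm \frac12 \Ric(e_i) \cdot \Psi$ shows that
$|\Ric| |\Psi| \le C |\nabla^2 \Psi|$. Integrating over $M \times [0,1]$ and using $R \ge - \epsilon$, we obtain
\begin{equation} \label{8.2}
\iint G \le C N, \qquad \text{where} \quad
G = |\nabla^2 \Psi|^2 + |\Rm| |\nabla \Psi|^2 + |\Ric|^2 |\Psi|^2.
\end{equation}

We now repeat part of Section \ref{sect3} with the weight $U = |\Psi|^2$. We have
\[
\frac{d}{dt} \int_M t R^2 U \, dV = \int_M \left( U \, \Box (t R^2) +
t R^2 \left( \partial_t U + \triangle U - R U \right) \right) dV.
\]
Here $\Box (t R^2) \le C |\Ric|^2 - 2 t |\nabla R|^2$ and $t R^2 \le C |\Ric|$. Also,
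$|\partial_t U| + |\triangle U| \le C ( |\Psi| |\nabla^2 \Psi| + |\nabla \Psi|^2 )$. Hence (\ref{8.2}) gives
$\iint t |\nabla R|^2 U \le C N$.

Let $E$ and $Q$ be as in Section \ref{sect3}, with $F = f$ and $T = 1$. Inequality (\ref{3.8}) holds with $dV$ in place of $d\mu$,
by the same proof. We apply it to $Y = E \Psi$ and to $Y = |\nabla f|^2 \Psi$. In both cases $|Y| \le C |\Psi|$ at time one, and
Lemma \ref{lem2} gives $t^2 |\nabla_t Y|^2 \le C (G + t |\nabla R|^2 U)$. Therefore
\begin{equation} \label{8.3}
\iint Q U \le C N.
\end{equation}

Finally, $\partial_t |\nabla f|^2 = 2 \Ric(\nabla f, \nabla f) - 2 \langle \nabla R, \nabla f \rangle$. After integrating by parts,
\begin{align*}
\frac{d}{dt} \int_M |\nabla f|^2 U \, dV = \int_M \Big( & 2 R (E - R) U + 2 R \langle \nabla f, \nabla U \rangle +
|\nabla f|^2 \partial_t U \\
& + \left( 2 \Ric(\nabla f, \nabla f) - R |\nabla f|^2 \right) U \Big) \, dV.
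\end{align*}
The integrand is bounded in absolute value by $C (G + Q U)$. Since $f = 0$ at time one, the proposition follows from
(\ref{8.2}) and (\ref{8.3}).
\end{proof}

\section{Dirac operators} \label{sect9}

In this section we identify the domain of the closure of $\hD$ and prove Theorem \ref{thm4}. We take the constant $\epsilon$ of
Sections \ref{sect6} and \ref{sect7} to be small enough for Proposition \ref{prop6}.

Let $M$ be spin and let $SM$ be the spinor bundle of $\bg$. Using the isometry $b$, we regard $SM$ as the spinor bundle of any
admissible metric $g$. We trivialize the quarter density bundle by $\bV^{1/4}$. Then the Hilbert space of
\cite[Section 8]{Lott25} is $L^2(SM, dm)$, and the operators there are
\[
\hn \psi = w^{-1} \nabla (w \psi) = \nabla \psi - \frac14 df \otimes \psi, \qquad
\hD \psi = \sum_a \overline{e}_a \cdot \hn_{e_a} \psi.
\]
By (\ref{2.2}), $\hn - \bn$ depends linearly on $S$, and
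\begin{equation} \label{9.1}
|\hn \psi - \bn \psi| \le C |S| |\psi|.
\end{equation}
If $g$ is smooth then $\psi \mapsto w \psi$ is a unitary equivalence between $\hD$ and the usual Dirac operator. To compare
different metrics, we use the unitary map $\psi \mapsto [\psi] = w^{-1} \psi$ from $L^2(SM, dm)$ to $L^2(SM, \bV)$.

Let $\cE_g$ be the space of sections $\psi \in W^{1,1}$ for which
\[
\| \psi \|_{\cE_g}^2 = \int_M \left( |\psi|^2 + |\hn \psi|^2 + |df|^2 |\psi|^2 \right) dm
\]
is finite.

\begin{lemma} \label{lem6}
Suppose that $g_i \rightarrow g$ weakly, and that $\psi_i \in \cE_{g_i}$. Then with a constant independent of $i$,
\begin{equation} \label{9.2}
\int_M \Lambda_i^2 |\psi_i|^2 \, dm_i \le C \int_M \left( |\psi_i|^2 + |\hn \psi_i|^2 \right) dm_i.
\end{equation}
If $\| \psi_i \|_{\cE_{g_i}}$ is bounded then there is some $\psi \in \cE_g$ so that along a subsequence,
$[\psi_i] \rightarrow [\psi]$ in $L^2$ and $[\hn \psi_i] \rightarrow [\hn \psi]$ weakly in $L^2$.
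\end{lemma}
\begin{proof}
Suppose that the integral on the right-hand side of (\ref{9.2}) is bounded. By Kato's inequality,
$|d (w_i |\psi_i|)|_{\bg} \le \Lambda_i w_i^2 |[\hn \psi_i]|$. Hence $w_i |\psi_i|$ is bounded in $W^{1, 2n/(n+1)}$, and so in
$L^{2n/(n-1)}$. By H\"older's inequality, $\Lambda_i^{5n} w_i |\psi_i|$ is bounded in $L^r$ for some $r > 2$. As
$w_i^{-2} \le \Lambda_i^{n/2}$, this proves (\ref{9.2}).

By (\ref{9.1}), we can write
\begin{equation} \label{9.3}
\bn \psi_i = P_1(g_i) [\hn \psi_i] + P_2(g_i) \left( [S_i] \otimes \psi_i \right),
\end{equation}
where $P_1$ is invertible and $|P_1| + |P_2| \le C \Lambda w$. Thus $\{ \psi_i \}$ is bounded in $W^{1, r^\prime}$ for some
$r^\prime > 1$. A subsequence converges in measure to some $\psi \in W^{1, r^\prime}$. By the $L^r$ bound, the sections $[\psi_i]$ and
the coefficients of $[S_i]$ in (\ref{9.3}) converge in $L^2$. We can therefore pass to the limit in (\ref{9.3}). This shows that any
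weak limit of $[\hn \psi_i]$ equals $[\hn \psi]$. In the same way, $[df_i] \otimes \psi_i$ converges weakly to $[df] \otimes \psi$. Hence
$\psi \in \cE_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
The metric $g_0$ is the initial metric of an $\epsilon$-flow $g(t)$, and $\bg = g(1)$. For $0 < t \le \frac12$, the Lichnerowicz
formula and Proposition \ref{prop6}, applied to $\Psi = w \psi$, give
\begin{equation} \label{9.4}
\| \psi \|_{\cE_{g(t)}} \le C \left\| (\hD \pm \sqrt{-1}) \psi \right\|_{L^2(dm_t)}
\end{equation}
for smooth $\psi$. By Proposition \ref{prop3}, if $\psi$ is a fixed smooth section then $[\psi]$, $[\hn \psi]$ and
$[df] \otimes \psi$ converge in $L^2$ as $t \rightarrow 0$. Hence the symmetry of $\hD$, the Lichnerowicz formula (\ref{1.3}) and the
estimate (\ref{9.4}) all hold for $g_0$. By Lemma \ref{lem6}, the domain of the closure of $\hD$ is contained in $\cE_{g_0}$.

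We claim that the domain is all of $\cE_{g_0}$. Take $\psi \in \cE_{g_0}$ and put $\psi_k = \min(1, k/|\psi|) \, \psi$. Since $\nabla$ is a
metric connection, $|d|\psi|| \le |\hn \psi| + \frac14 |df| |\psi|$. Therefore
\[
|\hn (\psi - \psi_k)| \le \left( 2 |\hn \psi| + |df| |\psi| \right) 1_{\{ |\psi| > k \}},
\]
so $\psi_k \rightarrow \psi$ in $\cE_{g_0}$. Thus we can assume that $\psi$ is bounded. Then $\bn \psi \in L^2(dm_0)$, by (\ref{9.1}).
Hence $\psi$ is a finite linear combination of smooth sections, with coefficients in $W_{g_0}$. We apply Lemma \ref{lem3} to the
coefficients. This gives uniformly bounded smooth sections that converge to $\psi$ in measure and, by (\ref{9.1}), are bounded in
$\cE_{g_0}$. By Lemma \ref{lem6}, the pair $(\psi, \hD \psi)$ is in the weak closure of the graph of $\hD$ on smooth sections. The graph is a
linear subspace, so its weak closure is its closure. This proves the claim.

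Given $\eta \in L^2(SM, dm_0)$, choose $t_i \rightarrow 0$ and smooth sections $\eta_i$ with
$[\eta_i]_{g(t_i)} \rightarrow [\eta]_{g_0}$. For the smooth metric $g(t_i)$, solve $(\hD \pm \sqrt{-1}) \psi_i = \eta_i$. By (\ref{9.4}) and
Lemma \ref{lem6}, a subsequence converges to some $\psi \in \cE_{g_0}$ with $(\hD \pm \sqrt{-1}) \psi = \eta$. By the claim, the closures of
$\hD \pm \sqrt{-1}$ are surjective. Hence $\hD$ is essentially self-adjoint. Its resolvent is compact by (\ref{9.4}) and Lemma \ref{lem6}.

Now let $g_i$ be either the sequence $g(t_i)$ or the sequence of Theorem \ref{thm3}. The estimate (\ref{9.4}) holds for the $g_i$ with a
uniform constant. In the second case, the function $f_i$ differs from the one in Proposition \ref{prop6} by
$\log (\dvol_{g_i(1)} / \bV)$. The differential of this function has norm at most $C \Lambda_i$, so its contribution is controlled by
(\ref{9.2}).

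Let $J_i$ and $J$ be the resolvents $(\hD - \sqrt{-1})^{-1}$ for $g_i$ and $g_0$, transported to $L^2(SM, \bV)$. Suppose that
$\eta_i \rightarrow \eta$ weakly in this space. By Lemma \ref{lem6}, every subsequence of $\{ J_i \eta_i \}$ has a further subsequence that
converges in norm. Its limit comes from an element of $\cE_{g_0}$ that solves the limiting equation, so it equals $J \eta$. Since $J$ is compact,
we also have $J \eta_i \rightarrow J \eta$. Thus $(J_i - J) \eta_i \rightarrow 0$. This applies along any subsequence on which a bounded sequence
$\{ \eta_i \}$ converges weakly, so $\| J_i - J \| \rightarrow 0$.

Finally, suppose that $n$ is even. Choose $\lambda > 0$ so that $\pm \lambda$ are not eigenvalues of $\hD$. The spectral projections onto
$[- \lambda, \lambda]$ for the metrics $g(t_i)$ converge in norm to the one for $g_0$. For each metric, the supertrace of this finite rank projection
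is the index. By the Atiyah--Singer theorem for $g(t_i)$, the index for $g_0$ is $\widehat{A}(M)$.
\end{proof}

\begin{remark} \label{rem2}
If $\hR \ge \kappa \sqrt{\dvol_{g_0}}$ with $\kappa > 0$ then Theorem \ref{thm4} gives $\hD^2 \ge \kappa/4$ for the closure. Theorem 4 of
\cite{Lott25} gives the vanishing of the kernel of the minimal extension. For the metrics considered here, the cokernel vanishes as well.
\end{remark}

\end{document}
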